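\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{unremark}{Remark}
\numberwithin{equation}{section}

\title{Widths of Spheres and Random Waves in the large dimension limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
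We compute the volume spectrum of the round sphere in the limit of large dimension $d$, for polynomially many parameters. If $p \sim d^{\alpha}$ and $\alpha>0$ is not an integer, the $p$-width is asymptotic to $\sqrt{\lceil \alpha \rceil}$ times the area of the equator. The proof uses Benjamini--Schramm sampling: we show that every hypersurface of bounded normalized area is described, in the limit, by independent Gaussian random waves. This yields a sharp isoperimetric inequality of higher order. We also construct minimal hypersurfaces that obey the random wave model.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The volume spectrum of the round sphere}

Gromov \cite{Gromov} introduced a non-linear counterpart of the Laplace spectrum, in which hypersurfaces replace functions and area replaces energy. The $p$-width $\omega_p(M)$ of a compact Riemannian manifold is the min-max value of the area over $p$-parameter sweepouts of $M$. The widths grow like $p^{1/\dim M}$ \cite{Gromov,Guth}, satisfy a Weyl law \cite{LMN}, and are a main source of minimal hypersurfaces \cite{MN}.

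Computing them is an open problem, even for round spheres. Chodosh and Mantoulidis \cite{CM} solved it for $\Sp^2$, and a few other surfaces have been treated since, see \cite{MarxKuo,Sun}. On $\Sp^3$ Nurser \cite{Nurser} found the first seven widths. Neves \cite{Neves} asked how the widths are related to the spectrum of the Laplacian, in particular on the $n$-sphere, and whether the corresponding minimal hypersurfaces resemble nodal sets; see also \cite[\S 9]{MN}. Talipov \cite{Talipov} recently showed that the nodal sets in the span of the first $p+1$ eigenfunctions need not form an asymptotically optimal sweepout, although non-linear families of nodal sets do recover $\omega_p(M)$.

We consider the unit sphere $\Sp^{d-1} \subset \R^d$ and set
$$w_p(d) = \frac{\omega_p(\Sp^{d-1})}{\vol(\Sp^{d-2})}.$$
One has $w_p(d)=1$ for $p \leq d$. Beyond this range, zero sets of polynomials of degree $k$ give $w_p(d) \leq k$ for $p$ up to about $d^k/k!$, while the general bounds of \cite{Gromov,Guth} involve constants that depend on $d$. Our main result gives the exact limit.

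\begin{theorem} \label{T:main}
Let $k \geq 2$ and let $(p_d)$ be a sequence of integers such that
$$\frac{p_d}{d^{k-1}} \to \infty \quad \mbox{and} \quad \limsup_{d \to \infty} \frac{p_d}{d^k} < \frac{1}{k!}.$$
Then $w_{p_d}(d) \to \sqrt{k}$ as $d \to \infty$.
\end{theorem}

In particular $w_{\lfloor d^\alpha \rfloor}(d) \to \sqrt{\lceil \alpha \rceil}$ for every non-integral $\alpha>0$. In the range of the theorem the $p$-th Laplace eigenvalue is $\lambda_p = k(k+d-2)$. Since $\vol(\Sp^{d-2}) \sim \sqrt{d/2\pi}\, \vol(\Sp^{d-1})$, the analogy between the two spectra becomes an asymptotic identity:
\begin{equation} \label{E:identity}
\omega_p(\Sp^{d-1}) \sim \sqrt{\frac{\lambda_p}{2\pi}} \ \vol(\Sp^{d-1}).
\end{equation}
Theorem \ref{T:main} also holds for the Euclidean ball, see \S \ref{s:conclusion}.

\begin{unremark}
Theorem \ref{T:main} solves the problem in the large dimension limit and in the polynomial range only. It gives no exact value for fixed $d$ and does not determine the constant in the Weyl law. In the transition windows $d^k/k! \leq p \leq Cd^k$ it only shows, by monotonicity, that the limit points of $w_p(d)$ lie in $[\sqrt{k},\sqrt{k+1}]$.
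\end{unremark}

\subsection*{A random viewpoint: the dimension aspect}

Abert, Bergeron and Le Masson \cite{ABL} study a deterministic eigenfunction by looking at it from a random point and a random frame. This Benjamini--Schramm (BS) sampling produces an invariant random field in the limit, and probabilistic properties of that field are then turned into statements about the eigenfunction. They let either the eigenvalue or the volume tend to infinity. We apply their idea with the dimension as the large parameter.

Let $\phi_d$ be a spherical harmonic of degree $k$ on $\Sp^{d-1}$ and let $U : \R^m \to \R^d$ be a uniformly random linear isometry. Then $\phi_d \circ U$ is a random polynomial on $\Sp^{m-1}$. The \emph{Gaussian wave of degree $k$} is the centered Gaussian field $W_k$ with covariance
$$\E [W_k(s) W_k(t)] = \langle s , t \rangle^k \qquad (s,t \in \Sp^{m-1}).$$
We say that $(\phi_d)$ \emph{BS-converges} to $W_k$ if $\phi_d \circ U$ converges in law to $W_k$ for every $m$.

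The field $W_k$ is Kostlan's random polynomial. It has $2\sqrt{k}$ zeros on a great circle on average \cite{EK}, whereas the maximal number of zeros is $2k$. So Theorem \ref{T:main} says that the widths are governed by the average number of real roots. For the upper bound we build a sweepout by nodal sets of harmonics \emph{all} of which BS-converge to $W_k$.

\subsection*{A deterministic viewpoint: isoperimetry of higher order}

The lower bound is the main part of the work, since an arbitrary sweepout has nothing to do with polynomials. We encode a hypersurface by a function $f : \Sp^{d-1} \to \{\pm 1\}$ of bounded variation. We write $\A(f)$ for the perimeter of $\{f=1\}$ divided by $\vol(\Sp^{d-2})$, and we extend $f$ to a $0$-homogeneous function on $\R^d$. Let $\gamma_d$ be the standard Gaussian measure.

We call a sequence $(f_d)$ of such functions \emph{$k$-uniform} if
$$\int f_d \, e^{i q_d} \, d\gamma_d \to 0$$
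for every sequence of real polynomials $q_d$ of degree $<k$ that is bounded in $L^2(\gamma_d)$. We say that $(f_d)$ \emph{follows the random wave model of degree $k$} if there are spherical harmonics $\phi_d$ of degree $k$ that BS-converge to $W_k$ and satisfy $\| f_d - \sgn \phi_d \|_{L^2(\gamma_d)} \to 0$.

\begin{theorem} \label{T:iso}
Let $k \geq 1$ and let $(f_d)$ be $k$-uniform. Then $\liminf \A(f_d) \geq \sqrt{k}$. If $\A(f_d) \to \sqrt{k}$, then $(f_d)$ follows the random wave model of degree $k$.
\end{theorem}

For $k=1$ this is the asymptotic form of L\'evy's isoperimetric inequality for sets of half volume. In general we show that a sequence with $\A(f_d)$ bounded is, in the limit, a function of independent Gaussian waves of various degrees. Uniformity means that this function is still balanced after conditioning on the waves of degree $<k$. We then apply Gaussian isoperimetry to the remaining waves.

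A Borsuk--Ulam argument shows that sweepouts with many more than $d^{k-1}$ parameters contain a $k$-uniform sequence. This gives the lower bound, and it shows that random waves cannot be avoided.

\begin{cor} \label{C:rigid}
Let $(p_d)$ be as in Theorem \ref{T:main} and let $\Phi_d$ be $p_d$-sweepouts of $\Sp^{d-1}$ whose maximal area is $(1+o(1))\, \omega_{p_d}(\Sp^{d-1})$. Then there are members $f_d$ of $\Phi_d$ that follow the random wave model of degree $k$.
\end{cor}

Our description of the limits is a soft form of the regularity lemma of De and Servedio \cite{DS} for Gaussian polynomials. It is also close to work of Kane \cite{Kane} and of Herry, Malicet and Poly \cite{HMP}. That a set of Gaussian perimeter $\Gamma$ is approximated by polynomials of degree $O(\Gamma^2)$ was shown by Klivans, O'Donnell and Servedio \cite{KOS}. This accounts for the order of magnitude $\sqrt{k}$ but cannot give the constant: on Gaussian space, for large $R$, the function $\sgn \sin (R x_1)$ has almost no mass in degrees below $(1-\varepsilon)R^2$, and its perimeter is only about $\sqrt{2/\pi}\, R$ times that of a half-space. This is why we test against phases $e^{iq}$.

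\subsection*{Minimal hypersurfaces}

Our last result shows that each value $\sqrt{k}$ is the limiting area of minimal hypersurfaces that do resemble nodal sets.

\begin{theorem} \label{T:min}
Let $k \geq 2$. For all large $d$ there is $f_d : \Sp^{d-1} \to \{\pm 1\}$ such that the boundary of $\{f_d = 1\}$ is stationary, and is a smooth embedded minimal hypersurface outside a closed set of dimension at most $d-9$. Moreover $\A(f_d) \to \sqrt{k}$, and $(f_d)$ follows the random wave model of degree $k$.
\end{theorem}

For $k=2$ the Clifford hypersurfaces with factors of nearly equal dimension are examples. In general we minimize area under a symmetry constraint, and check uniformity by an ergodicity argument modeled on the mixing of Gaussian waves in \cite{ABL}. We do not claim that these hypersurfaces realize a width exactly.

\bigskip

Section \ref{S:sweep} collects definitions and two classical estimates. In Section \ref{S:waves} we describe BS limits in the dimension aspect. Theorem \ref{T:iso} is proved in Section \ref{S:iso}, Theorem \ref{T:main} and Corollary \ref{C:rigid} in Section \ref{S:widths}, and Theorem \ref{T:min} in Section \ref{S:min}. Section \ref{S:problems} lists what remains open.

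\section{Sweepouts and sampling} \label{S:sweep}

\subsection{Sweepouts}
Let $\mathcal{C}_d$ be the set of functions $\Sp^{d-1} \to \{\pm 1\}$ of bounded variation, with the $L^1$ topology. The boundary map identifies $\mathcal{C}_d/\{\pm 1\}$ with the space of mod $2$ hypercycles in the flat topology, see \cite[\S 5]{MN2}.

\begin{definition}
Let $Y$ be a finite complex. A continuous map $\Phi : Y \to \mathcal{C}_d / \{\pm 1\}$ is a \emph{$p$-sweepout} if the class $\alpha \in H^1(Y;\Z/2)$ of the pulled back double cover $\widetilde{Y} \to Y$ satisfies $\alpha^p \neq 0$. We also require that there is no concentration of mass: the area of the members of $\Phi$ in balls of radius $r$ tends to $0$ uniformly with $r$. Then
$$w_p(d) = \inf_\Phi \, \sup_{y \in Y} \A(\Phi(y)).$$
\end{definition}

We use two consequences of the definition. An odd continuous map $\Sp^p \to \mathcal{C}_d$ without concentration of mass defines a $p$-sweepout. And if $\Phi$ is a $p$-sweepout and $m \leq p$, then every odd continuous map $\widetilde{Y} \to \R^m$ has a zero, since otherwise $\alpha$ would be pulled back from $\R \mathrm{P}^{m-1}$.

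\subsection{Sampling the area}
For $0 \leq \rho < 1$ let $P_\rho$ be the Mehler operator,
$$P_\rho f(x) = \E f(\rho x + \sqrt{1-\rho^2}\, X'),$$
where $X'$ has law $\gamma_d$. Scalar products and norms of functions are those of $L^2(\gamma_d)$. The following is Ledoux's inequality \cite{Ledoux} for cones.

\begin{lem} \label{L:ledoux}
For $d \geq 3$, $f \in \mathcal{C}_d$ and $0<\theta \leq \pi/2$ we have
$$1 - \langle f , P_{\cos \theta} f \rangle \leq \frac{2\theta}{\pi} \, \A(f).$$
\end{lem}
\begin{proof}
Let $X_s = X \cos s + X' \sin s$, with $X,X'$ independent of law $\gamma_d$. The left hand side is $\E |f(X_0) - f(X_\theta)|$. The velocity of $X_s$ is a standard Gaussian vector independent of $X_s$. So for a smooth function $h$ on the sphere,
$$\E |h(X_0) - h(X_\theta)| \leq \theta \sqrt{\frac{2}{\pi}} \ \frac{\E |X|^{-1}}{\vol(\Sp^{d-1})} \int_{\Sp^{d-1}} |\nabla h| = \frac{\theta}{\pi \, \vol(\Sp^{d-2})} \int_{\Sp^{d-1}} |\nabla h| .$$
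Now approximate $f$ in $L^1$ by smooth functions whose total variations converge to that of $f$, which is $2 \A(f) \vol(\Sp^{d-2})$.
\end{proof}

\subsection{Random subspaces}
For a compact subset $K$ of a Euclidean space $V$ let $\ell(K) = \E \sup_{v \in K} \langle \xi , v \rangle$, where $\xi$ is a standard Gaussian vector in $V$.

\begin{lem} \label{L:gordon}
Let $K$ be compact, convex and symmetric, let $r>0$, and let $m > 1 + \ell(K)^2/r^2$ be an integer. There is a linear map $\Gamma : V \to \R^m$ that vanishes at no $v \in K$ with $|v| \geq r$.
\end{lem}
\begin{proof}
Let $D$ be the set of unit vectors of $r^{-1}K$. It contains $v/|v|$ for each such $v$, and we may assume it is non-empty. For a matrix $\Gamma$ with independent standard Gaussian entries, Gordon's inequality \cite{Gordon} gives
$\E \min_{v \in D} |\Gamma v| \geq \sqrt{m-1} - \ell(D)$, and this is positive.
\end{proof}

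\section{Gaussian waves in large dimension} \label{S:waves}

\subsection{Notation}
We refer to \cite{NP} for this paragraph. Let $\mathcal{W}_n$ be the $n$-th Wiener chaos of $L^2(\gamma_d)$, that is, the space of polynomials of degree $\leq n$ orthogonal to those of degree $<n$. Let $\Pi_n$ be the projection onto it, so that $P_\rho = \sum_n \rho^n \Pi_n$. By hypercontractivity, for $2 \leq r < \infty$ the $L^r$ and $L^2$ norms are equivalent on polynomials of bounded degree, uniformly in $d$.

Each $u \in \mathcal{W}_n$ is of the form $I_n(T) = \Pi_n \langle T , x^{\otimes n} \rangle$ for a unique symmetric $n$-tensor $T$, and $\|u\|^2 = n! \, |T|^2$. If $T$ is traceless, $I_n(T)$ is the harmonic polynomial $\langle T , x^{\otimes n} \rangle$ itself. We set
$$\|u\|_* = \|T\|_* = \max_{0<r<n} \ \max \{ \langle T , A \otimes B \rangle \; : \; |A| = |B| = 1 \},$$
where $A$ and $B$ have orders $r$ and $n-r$. By convention $\|u\|_* = 0$ if $n=1$. Since $T$ is symmetric we may take $A$ and $B$ symmetric, and then
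\begin{equation} \label{E:triple}
\int I_n(T) I_r(A) I_{n-r}(B) \, d\gamma_d = n! \, \langle T , A \otimes B \rangle .
\end{equation}

\begin{definition}
An $L^2$-bounded sequence $u_d \in \mathcal{W}_n$, $n \geq 1$, is \emph{primitive} of degree $n$ if $\|u_d\|_* \to 0$.
\end{definition}

We use the fourth moment theorem of Nualart--Peccati and Peccati--Tudor \cite[Theorems 5.2.7 and 6.2.3]{NP} in the following form. Consider finitely many sequences $I_n(T_d)$, each in a chaos of fixed degree, whose covariances converge. If the contractions $T_d \otimes_r T_d$, $0<r<n$, tend to $0$ for each of them, then they converge jointly in law to a Gaussian vector. Viewing $T$ as a matrix one sees that $|T \otimes_r T| \leq \|T\|_* |T|$. So the theorem applies to primitive sequences.

\subsection{Sampling primitive sequences}

\begin{lem} \label{L:sample}
Let $(g_{1,d}), \ldots , (g_{l,d})$ be primitive sequences of degrees $k_1, \ldots , k_l$ with $\langle g_{i,d} , g_{j,d} \rangle \to \delta_{ij}$. Let $X$ be a $d \times m$ matrix with independent standard Gaussian entries. Then the finite dimensional distributions of the fields $t \mapsto g_{i,d}(Xt)$ on $\Sp^{m-1}$ converge jointly, with all moments, to those of independent Gaussian waves of degrees $k_1 , \ldots , k_l$.
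\end{lem}
\begin{proof}
If $g = I_n(T)$ and $|t|=1$, then $g(Xt)$ lies in the $n$-th chaos of $\R^{dm}$. Its tensor $T \otimes t^{\otimes n}$ has the same norm $\| \cdot \|_*$ as $T$. By Mehler's formula,
$$\E [ g_{i,d}(Xs) g_{j,d}(Xt)] = \langle s , t \rangle^{k_i} \langle g_{i,d} , g_{j,d} \rangle .$$
The fourth moment theorem gives the convergence in law, and hypercontractivity gives that of moments.
\end{proof}

\begin{prop} \label{P:area}
Let $(u_d)$ be a primitive sequence of homogeneous harmonic polynomials of degree $k$ with $\|u_d\| \to 1$. Then the spherical harmonics $\phi_d(x) = u_d(\sqrt{d}\, x)$ BS-converge to $W_k$, and $\limsup \A(\sgn u_d) \leq \sqrt{k}$.
\end{prop}
\begin{proof}
Write the polar decomposition of $X$ as $X = \sqrt{d}\, UQ$. Then $U$ is a uniformly random isometry and $Q$ tends to the identity in probability. We have $\phi_d(Ut) = u_d(XQ^{-1}t)$, and homogeneous polynomials of degree $k$ in $t \in \R^m$ form a finite dimensional space. So the first claim follows from Lemma \ref{L:sample}.

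Now take $m=2$. By Crofton's formula,
$$\A(\sgn u_d) \leq \tfrac12 \, \E \, \# \{ t \in \Sp^1 \; : \; \phi_d(Ut) = 0 \}.$$
The number of zeros is almost surely at most $2k$, and it is locally constant near any form with simple zeros. Almost surely $W_k$ has simple zeros. Hence the expectation converges to the expected number of zeros of $W_k$ on $\Sp^1$, which is $2\sqrt{k}$ \cite{EK}.
\end{proof}

\subsection{The limit space}
Fix a non-principal ultrafilter on the set of dimensions. In this paragraph limits, and in particular primitivity, are understood along it. Lemma \ref{L:sample} remains valid, since for a given test function one can pass to an ordinary subsequence with the same limits.

Let $\cL$ be the Hilbert space of bounded sequences $u_d \in L^2(\gamma_d)$, modulo those with $\|u_d\| \to 0$. The operators $\Pi_n$ and $P_\rho$ act on $\cL$. We still have $P_\rho = \sum \rho^n \Pi_n$, as the series converges in norm uniformly in $d$. Let $H_n$ be the range of $\Pi_n$, let $H_{\leq n} = H_0 \oplus \cdots \oplus H_n$, and let $\cL_0$ be the closed span of all the $H_n$. We always represent elements of $H_{\leq n}$ by polynomials of degree $\leq n$. By hypercontractivity, multiplication is a well defined continuous map $H_{\leq r} \times H_{\leq s} \to H_{\leq r+s}$. The primitive sequences form a closed subspace $\mathcal{N}_n$ of $H_n$.

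A \emph{system of waves} is an at most countable orthonormal family $g = (g_i)_{i \in I}$ with $g_i \in \mathcal{N}_{k_i}$. Let $\gamma$ be the product Gaussian measure on $\R^I$. By Lemma \ref{L:sample} the map $\psi \mapsto \psi(g)$, defined on polynomials, extends to an isometry
$$J_g : L^2(\R^I , \gamma) \to \cL_0 .$$
If $\psi$ is bounded, almost everywhere continuous and depends on finitely many variables, we still have $J_g \psi = \psi(g)$. Indeed Lemma \ref{L:sample} gives $\| \psi(g) - Q(g) \| = \|\psi - Q\|$ for every polynomial $Q$.

Let $P_\rho^g$ be the operator on $L^2(\R^I,\gamma)$ that acts as $P_{\rho^{k_i}}$ in the $i$-th variable. The next proposition says that Gaussian waves account for all of $\cL_0$.

\begin{prop} \label{P:structure}
\begin{enumerate}
\item Every element of $H_{\leq n}$ is a limit of polynomials in primitive elements of degrees $\leq n$.
\item Every element of $\cL_0$ lies in the range of $J_g$ for some system of waves $g$.
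\item For every system of waves, $P_\rho J_g = J_g P^g_\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal{Q}_n \subset H_{\leq n}$ be the span of the products of primitive elements whose degrees add up to at most $n$, the empty product included. We show by induction that it is dense in $H_{\leq n}$. This is clear for $n=0$. Let $u \in H_{\leq n}$ be orthogonal to $\mathcal{Q}_n$. By induction $u$ is orthogonal to $H_{\leq n-1}$, so $u \in H_n$. By induction and continuity of multiplication, $u$ is also orthogonal to all products $ab$ with $a \in H_r$, $b \in H_{n-r}$ and $0<r<n$. Apply \eqref{E:triple} to tensors $A_d, B_d$ that realize $\|u_d\|_*$. It follows that $u$ is primitive. Hence $u \in \mathcal{Q}_n$ and $u=0$. This proves (1).

By (1), an element of $\cL_0$ is a limit of polynomials in countably many primitive elements. Orthonormalizing these in each degree gives (2).

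For (3), apply Lemma \ref{L:sample} at two points with $\langle s,t \rangle = \rho$. This gives
$$\langle P_\rho J_g \psi , J_g \psi' \rangle = \langle P_\rho^g \psi , \psi' \rangle$$
for polynomials, hence for all $\psi, \psi'$. Since $P_\rho^2 = P_{\rho^2}$, the three numbers $\|P_\rho J_g \psi\|^2$, $\langle P_\rho J_g \psi , J_g P^g_\rho \psi \rangle$ and $\|J_g P^g_\rho \psi\|^2$ are all equal to $\|P^g_\rho \psi\|^2$. Therefore $P_\rho J_g \psi = J_g P_\rho^g \psi$.
\end{proof}

\section{The isoperimetric inequality} \label{S:iso}

We now prove Theorem \ref{T:iso}. Let $(f_d)$ be $k$-uniform. Fix a non-principal ultrafilter along which $\A(f_d)$ has a finite limit $\A_\infty$, and let $f \in \cL$ be the class of $(f_d)$.

\subsection{Passing to the limit}
By Lemma \ref{L:ledoux}, $\langle f , P_\rho f \rangle \to 1 = \|f\|^2$ as $\rho \to 1$. Hence $f \in \cL_0$, and $f = J_g F$ for some system of waves $g$. If $\psi$ is bounded, continuous and depends on finitely many variables, then
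$$\big\| \, |\psi| - 1 \big\| = \big\| \, |\psi(g)| - |f| \, \big\| \leq \| \psi(g) - f \| = \| \psi - F \|.$$
Letting $\psi$ tend to $F$ we see that $F$ takes its values in $\{ \pm 1\}$. By Lemma \ref{L:ledoux} and Proposition \ref{P:structure}(3),
\begin{equation} \label{E:sens}
1 - \langle F , P^g_{\rho} F \rangle \leq \frac{2}{\pi} \, \A_\infty \arccos \rho .
\end{equation}

Split the variables as $(y,z)$, where $y$ collects those with $k_i<k$ and $z$ those with $k_i \geq k$. By uniformity, $F$ is orthogonal to $e^{i \langle t , y \rangle}$ for every finitely supported $t$. Therefore
\begin{equation} \label{E:balanced}
\int F(y,z) \, d\gamma(z) = 0 \quad \mbox{for almost every } y.
\end{equation}

\subsection{The inequality}
Let $S_\tau$ be the Mehler operator of parameter $\tau$ in the variables $z$ alone. Both $P^g_\rho$ and $S_{\rho^k}$ are diagonal in the Hermite basis, and comparing eigenvalues gives $P^g_\rho \leq S_{\rho^k}$. We now use the rotation argument of Kindler and O'Donnell \cite{KO}. With $\tilde z$ an independent copy of $z$, set
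$$D(\theta) = 1 - \langle F , S_{\cos \theta} F \rangle = \E \, | F(y,z) - F(y , z \cos \theta + \tilde z \sin \theta) | .$$
The law of $(z, \tilde z)$ is invariant under rotations, so the triangle inequality gives $D(\theta) \leq m D(\theta/m)$ for every integer $m \geq 1$. By \eqref{E:sens},
$$m D(\theta/m) \leq \frac{2m}{\pi} \, \A_\infty \arccos \big( \cos(\theta/m)^{1/k} \big).$$
Letting $m \to \infty$ we obtain
\begin{equation} \label{E:D}
D(\theta) \leq \frac{2\theta}{\pi} \, \frac{\A_\infty}{\sqrt{k}} \qquad (0 < \theta \leq \pi/2).
\end{equation}
By \eqref{E:balanced} we have $D(\pi/2) = 1$. Hence $\A_\infty \geq \sqrt{k}$. The ultrafilter being arbitrary, this proves the first part of Theorem \ref{T:iso}.

\subsection{The case of equality}

\begin{lem} \label{L:equality}
If $\A_\infty = \sqrt{k}$, then $F = \sgn \langle v , z \rangle$ for a unit vector $v \in \ell^2$ supported on the indices with $k_i = k$.
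\end{lem}
\begin{proof}
By \eqref{E:D} we have $\langle F , S_\tau F \rangle \geq \frac{2}{\pi} \arcsin \tau$. By \eqref{E:balanced},
$$\langle F , S_\tau F \rangle = \tau \, \E |b(y)|^2 + O(\tau^2), \quad \mbox{where } b(y) = \int F(y,z) \, z \, d\gamma(z) \in \ell^2.$$
So $\E |b|^2 \geq 2/\pi$. On the other hand, if $b(y) \neq 0$ and $v(y) = b(y)/|b(y)|$, then
$$|b(y)| = \int F(y,z) \langle v(y) , z \rangle \, d\gamma(z) \leq \int |\langle v(y) , z \rangle| \, d\gamma(z) = \sqrt{2/\pi}.$$
Equality must hold almost everywhere, and so $F(y,z) = \sgn \langle v(y) , z \rangle$.

Let $\rho = \cos \theta$, and let $(y',z')$ be a copy of $(y,z)$ whose $i$-th coordinate has correlation $\rho^{k_i}$ with the original one. Write $v = v(y)$ and $v' = v(y')$. Given $y$ and $y'$, the standard Gaussian variables $\langle v , z \rangle$ and $\langle v' , z' \rangle$ have correlation $c = \sum_i \rho^{k_i} v_i v_i'$. Their signs differ with probability $\frac1\pi \arccos c$. Since $\arccos c \geq \sqrt{2-2c}$, inequality \eqref{E:sens} gives
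\begin{equation} \label{E:c}
\E \sqrt{2-2c} \leq \sqrt{k} \, \theta ,
\end{equation}
where
$$2-2c = \sum_i (1-\rho^{k_i})(v_i^2 + v_i'^2) + \sum_i \rho^{k_i} (v_i - v_i')^2 .$$

First, $2-2c \geq (1-\rho^k) + \sum_i (1-\rho^{k_i}) v_i^2$. Divide \eqref{E:c} by $\theta$ and let $\theta \to 0$. By Fatou's lemma,
$$\E \Big( \frac{k}{2} + \frac12 \sum_i k_i v_i^2 \Big)^{1/2} \leq \sqrt{k}.$$
As all these $k_i$ are at least $k$, the vector $v(y)$ is almost surely supported on the indices with $k_i=k$.

Hence $2-2c = 2(1-\rho^k) + \rho^k |v-v'|^2$. Its square root is a convex function of $|v-v'|$, so Jensen's inequality and \eqref{E:c} give
$$2(1-\rho^k) + \rho^k \big( \E |v-v'| \big)^2 \leq k \theta^2 .$$
Since $2(1-\rho^k) = k\theta^2 + O(\theta^4)$, we get $\E |v(y) - v(y')| = O(\theta^2)$.

Finally let $\theta_i = \arccos \rho^{k_i} \sim \sqrt{k_i}\, \theta$, let $\tilde y$ be an independent copy of $y$, and put $y_i^{(j)} = y_i \cos (j\theta_i) + \tilde y_i \sin (j \theta_i)$. Each pair $(y^{(j)}, y^{(j+1)})$ has the law of $(y,y')$. Taking $m = \lfloor 1/(\sqrt{k}\,\theta) \rfloor$ we find
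$$\E |v(y) - v(y^{(m)})|^2 \leq 2 \, \E |v(y) - v(y^{(m)})| = O(m\theta^2) = O(\theta).$$
Here $1 \leq k_i < k$, so for small $\theta$ all the correlations $\cos (m\theta_i)$ lie in $[0,1-\varepsilon]$, with $\varepsilon>0$ depending only on $k$. By the Hermite expansion, the left hand side is then at least $2\varepsilon \, \E |v - \E v|^2$. So $v$ is constant.
\end{proof}

\subsection{Conclusion of the proof}
Suppose that $\A(f_d) \to \sqrt{k}$. With $v$ as in Lemma \ref{L:equality}, $u = \sum v_i g_i$ is a unit vector of $\mathcal{N}_k$. For $\chi$ bounded and Lipschitz we have $J_g (\chi(\langle v , z \rangle)) = \chi(u)$, as one sees by truncating $v$. The limit law of $u$ is Gaussian, so we may let $\chi$ tend to the sign function. Thus $\|f_d - \sgn u_d\| \to 0$ for any representative $(u_d)$ of $u$. Moreover $\Pi_k f = \sqrt{2/\pi}\, u$, by Proposition \ref{P:structure}(3).

It remains to choose a harmonic representative. Let $f_d = \sum_l f_{d,l}$ be the expansion in spherical harmonics, and let
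$$h_{d,l}(x) = (|x|/\sqrt{d})^l f_{d,l}(x/|x|).$$
This is a homogeneous harmonic polynomial, so it lies in $\mathcal{W}_l$. Under $\gamma_d$ the variable $|x|/\sqrt{d}$ is independent of $x/|x|$ and tends to $1$ in every $L^r$, $r < \infty$. So $\|h_{d,l} - f_{d,l}\| \to 0$ for each $l$. The sum $\sum_{l>k} f_{d,l}$ is orthogonal to all polynomials of degree $\leq k$. Hence $(h_{d,k})$ represents $\Pi_k f$, and we may take $u_d = \sqrt{\pi/2}\, h_{d,k}$.

This sequence does not depend on the ultrafilter. So $\|u_d\| \to 1$, $\|u_d\|_* \to 0$ and $\|f_d - \sgn u_d\| \to 0$ hold as ordinary limits. Proposition \ref{P:area} now completes the proof of Theorem \ref{T:iso}. \qed

\section{Computation of the widths} \label{S:widths}

\subsection{A sweepout by Gaussian waves}

\begin{prop} \label{P:upper}
Let $k \geq 2$. There is a constant $C_k$ such that $\limsup w_{p_d}(d) \leq \sqrt{k}$ whenever $p_d \leq d^k/k! - C_k d^{k-1/3}$.
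\end{prop}
\begin{proof}
Let $V$ be the space of traceless symmetric $k$-tensors. It has dimension $d^k/k! + O(d^{k-1})$. Set
$$B = \{ T \in V \; : \; \|T\|_* \leq d^{-1/3} \},$$
and let $R : V \to B$ be the nearest point projection onto this symmetric convex set. The map $R$ is odd and continuous. If $|T|=1$ and $S \in B$, then
$$\langle T - R(T) , S \rangle \leq \langle T - R(T) , R(T) \rangle \leq 1 .$$
So $T-R(T)$ belongs to the polar body $B^\circ$. Consequently every unit tensor with $|R(T)| \leq d^{-1/6}$ lies in
$$K = B^\circ + \{ S \in V \; : \; |S| \leq d^{-1/6} \}.$$

Let $\xi$ be a standard Gaussian vector in $V$, so that $\ell(B^\circ) = d^{1/3} \, \E \|\xi\|_*$. By Jensen's inequality $\E \|\xi\|_*$ does not decrease if $\xi$ is replaced by a standard Gaussian vector in $(\R^d)^{\otimes k}$. The expected operator norm of an $a \times b$ Gaussian matrix is at most $\sqrt{a} + \sqrt{b}$. Hence $\E \|\xi\|_* \leq 2k \, d^{(k-1)/2}$, and
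$$\ell(K) \leq (2k+1) \, d^{k/2 - 1/6}.$$
By Lemma \ref{L:gordon} with $r=1$, there is a subspace $V' \subset V$ of codimension $O(d^{k-1/3})$ on whose unit sphere $|R(T)| > d^{-1/6}$.

For $T$ in this unit sphere let
$$u_T = \frac{I_k(R(T))}{\sqrt{k!}\, |R(T)|}.$$
It is a homogeneous harmonic polynomial with $\|u_T\|=1$ and $\|u_T\|_* \leq d^{-1/6}$. The map $T \mapsto \sgn u_T$ is odd. It is continuous in $L^1$ because nodal sets have measure zero. By Crofton's formula the nodal area in a ball of radius $r$ is $O_{d,k}(r^{d-2})$, so there is no concentration of mass. We have thus obtained a $p$-sweepout for every $p < \dim V'$.

For \emph{any} choice of unit tensors $T_d \in V'$ the sequence $(u_{T_d})$ is primitive. Choose $T_d$ so that the area is within $1/d$ of its supremum, and apply Proposition \ref{P:area}.
\end{proof}

\subsection{Finding a uniform member}
The phases $e^{iq}$ span an infinite dimensional space, so we cannot ask for exact orthogonality to all of them. We use instead that they have small metric entropy. Let $N = O(d^{k-1})$ be the dimension of the space of polynomials of degree $<k$ on $\R^d$.

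\begin{prop} \label{P:select}
For all $L, \varepsilon>0$ there is a constant $C(L,\varepsilon)$ with the following property. If $p \geq C(L,\varepsilon) N$, then every $p$-sweepout has a member $f$ such that
$$\Big| \int f e^{iq} \, d\gamma_d \Big| \leq 3 \varepsilon$$
for all real polynomials $q$ of degree $<k$ with $\|q\| \leq L$.
\end{prop}
\begin{proof}
The ball $\{\|q\| \leq L\}$ has an $\varepsilon$-net with $M \leq (1+2L/\varepsilon)^N$ elements. Let $h_1 , \ldots , h_{2M}$ be the functions $\cos q$ and $\sin q$ for $q$ in this net. The map $q \mapsto e^{iq}$ is $1$-Lipschitz in $L^2$. So it suffices to find a member with $|\langle f , h_j \rangle| \leq \varepsilon$ for all $j$.

Suppose there is none. For a member $f$ set
$$a_j(f) = \sgn ( \langle f , h_j \rangle ) \, \big( |\langle f , h_j \rangle| - \varepsilon \big)_+ \quad \mbox{and} \quad \Theta(f) = \frac{\sum_j a_j(f) h_j}{\sum_j |a_j(f)|}.$$
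Then $\Theta$ is a well defined, odd and continuous map on $\widetilde{Y}$. It takes its values in the convex hull $K$ of the $\pm h_j$, and $\|\Theta(f)\| \geq \langle f , \Theta(f) \rangle \geq \varepsilon$. Since $\|h_j\| \leq 1$, we have $\ell(K)^2 \leq 2 \log (4M)$. Lemma \ref{L:gordon} provides a linear map $\Gamma$ to $\R^m$, with
$$m \leq 2 + 2\varepsilon^{-2} \log (4M) \leq C(L,\varepsilon) N \leq p,$$
such that the odd map $\Gamma \circ \Theta$ has no zero. This is impossible for a $p$-sweepout.
\end{proof}

\subsection{Conclusion of the proofs} \label{s:conclusion}
Let $(p_d)$ be as in Theorem \ref{T:main} and let $\Phi_d$ be any $p_d$-sweepouts. Since $p_d/d^{k-1} \to \infty$, we may apply Proposition \ref{P:select} with $L_d \to \infty$ and $\varepsilon_d \to 0$ slowly enough. This gives a $k$-uniform sequence of members $f_d$ of $\Phi_d$, and $\liminf \A(f_d) \geq \sqrt{k}$ by Theorem \ref{T:iso}. Hence $\liminf w_{p_d}(d) \geq \sqrt{k}$. Together with Proposition \ref{P:upper} this proves Theorem \ref{T:main}.

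If the $\Phi_d$ are asymptotically optimal, then $\A(f_d) \to \sqrt{k}$. Corollary \ref{C:rigid} then follows from the second part of Theorem \ref{T:iso}. \qed

\begin{unremark}
The widths of the unit ball $\mathbf{B}^d$, defined with relative cycles as in \cite{Guth}, satisfy
$$w_p(d+2) \leq \frac{\omega_p(\mathbf{B}^d)}{\vol(\mathbf{B}^{d-1})} \leq w_p(d).$$
For the second inequality take cones over a sweepout of $\Sp^{d-1}$. For the first, pull back a sweepout by the projection $\Sp^{d+1} \to \mathbf{B}^d$. This map is $1$-Lipschitz and sends the volume to $2\pi$ times Lebesgue measure, and $\vol(\Sp^d) = 2\pi \, \vol(\mathbf{B}^{d-1})$. So the middle term also tends to $\sqrt{k}$ in the range of Theorem \ref{T:main}.
\end{unremark}

\section{Minimal hypersurfaces and ergodicity} \label{S:min}

In this section we prove Theorem \ref{T:min}. The reduction by symmetry goes back to Hsiang and Lawson \cite{HL}.

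\subsection{An equivariant minimizer}
Let $n$ be the largest even integer with $kn^2 \leq d$. View the first $kn^2$ coordinates of $\R^d$ as $n \times n$ matrices $X_1, \ldots , X_k$. The group $G = \SO(n)^k$ acts isometrically by $X_j \mapsto a_j X_j a_{j+1}^{-1}$, with indices modulo $k$, and fixes the other coordinates. This action commutes with the involution $\sigma$ that changes the sign of $X_1$. Call $f \in \mathcal{C}_d$ \emph{admissible} if it is $G$-invariant and $f \circ \sigma = -f$.

The harmonic polynomial $u_d = n^{-k/2} \tr (X_1 \cdots X_k)$ has norm $1$, and $\sgn u_d$ is admissible. Before symmetrization, the tensor of $u_d$ is a product of $k$ copies of $n^{-1/2}\, \mathrm{Id}$, one for each summation index. Any splitting of the $k$ matrices into two non-empty groups cuts at least two of these indices, so $\|u_d\|_* \leq 1/n$. Let $f_d$ minimize $\A$ among admissible functions; it exists by compactness in BV. By Proposition \ref{P:area},
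\begin{equation} \label{E:minarea}
\limsup \A(f_d) \leq \sqrt{k}.
\end{equation}

\begin{lem} \label{L:reg}
For $n \geq 256$ the boundary of $\{f_d=1\}$ is stationary, and it is smooth and embedded outside a closed set of dimension at most $d-9$.
\end{lem}
\begin{proof}
The first variation along a vector field equals the first variation along its average over $G \times \langle \sigma \rangle$. The flow of the averaged field preserves admissibility. So the first variation vanishes.

Let $x$ be a point with $\sigma x \notin Gx$. Choose a $G$-invariant neighborhood $\Omega$ of $Gx$ whose closure is disjoint from that of $\sigma \Omega$. Suppose a compactly supported modification of $f_d$ in $\Omega$ decreases the area. Averaging it over $G$ and taking a suitable level set gives, by the coarea formula, a $G$-invariant modification that decreases the area. Making the opposite modification in $\sigma \Omega$ then contradicts minimality. So $f_d$ minimizes area in $\Omega$. By the regularity theory of minimizing boundaries \cite[\S 37]{Simon}, its singular set there has codimension at least $8$ in the sphere.

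The points with $\sigma x \in Gx$ lie in the complex cone $Z \subset \C^d$ defined by
$$\tr \big( (X_1 \cdots X_k)^j \big) = 0, \qquad j = 1,3, \ldots , 15.$$
It suffices to see that $Z$ has codimension at least $8$, and for this that it meets some linear subspace of dimension $8$ only at the origin. Take $X_1 = \cdots = X_k$ diagonal, with an entry $t_i$ repeated $2^{i-1}$ times for $1 \leq i \leq 8$, and all other coordinates zero. With $s_i = t_i^k$ the equations read $\sum_i 2^{i-1} s_i^j = 0$. Group the non-zero $s_i$ according to the value of $s_i^2$. By Vandermonde's determinant, each group yields a relation $\sum \pm 2^{i-1} = 0$, which is impossible. So all the $t_i$ vanish.
\end{proof}

\subsection{Ergodicity}
In \cite{ABL} the mixing of the Gaussian wave comes from the decay of matrix coefficients given by the Howe--Moore theorem. Here Schur orthogonality plays that role.

\begin{lem} \label{L:erg}
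Every sequence $(f_d)$ of admissible functions is $k$-uniform.
\end{lem}
\begin{proof}
We first check that a $G$-invariant polynomial of degree $<k$ is $\sigma$-invariant. We may assume it is homogeneous in each $X_i$. It is then independent of some $X_j$, and we may assume $j>1$. The element of $G$ with $a_2 = \cdots = a_j = -\mathrm{Id}$ and all other $a_i = \mathrm{Id}$ changes the signs of $X_1$ and $X_j$ only. This proves the claim.

Fix an ultrafilter. By Proposition \ref{P:structure}(1), and since $q \mapsto e^{iq}$ is Lipschitz, it suffices to show that $\langle f , \psi(g) \rangle = 0$ when $\psi$ is bounded and continuous and $g$ is a finite system of waves of degrees $<k$. The norm $\| \cdot \|_*$ is convex and $G$-invariant, so the $G$-average of a primitive sequence is primitive. We may therefore assume that $g = (g^0,g^1)$, where the components of $g^0$ are $G$-invariant and those of $g^1$ have average zero.

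Every non-trivial irreducible representation of $G$ has dimension at least $n$. So if $h$ and $h'$ have average zero, Schur orthogonality gives
$$\int_G \langle h \circ a , h' \rangle^2 \, da \leq \frac1n \, \|h\|^2 \|h'\|^2 .$$
Given $M$, a random choice thus yields elements $b_1 , \ldots , b_M \in G$, depending on $d$, such that $(g^0 , g^1 \circ b_1 , \ldots , g^1 \circ b_M)$ is a system of waves. By Lemma \ref{L:sample} its components are independent in the limit. Let $\overline{\psi}$ be the Gaussian average of $\psi$ in the second group of variables. As $f$ is $G$-invariant,
$$\langle f , \psi(g) \rangle = \Big\langle f , \frac1M \sum_{l=1}^M \psi(g^0 , g^1 \circ b_l) \Big\rangle = \langle f , \overline{\psi}(g^0) \rangle + O(M^{-1/2}).$$
The last scalar product vanishes, because $\overline{\psi}(g^0)$ is $\sigma$-invariant and $f \circ \sigma = -f$. Let $M \to \infty$.
\end{proof}

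Theorem \ref{T:min} follows from Lemmas \ref{L:reg} and \ref{L:erg}, inequality \eqref{E:minarea} and Theorem \ref{T:iso}. \qed

\section{Some problems} \label{S:problems}

Proposition \ref{P:upper} shows that the step from $\sqrt{k}$ to $\sqrt{k+1}$ does not begin before $p = (1-o(1))\, d^k/k!$, which is where $\lambda_p$ jumps. We do not know whether it is completed there.

\begin{problem}
Does $w_p(d)$ tend to $\sqrt{k+1}$ when $p \sim t d^k$ with $t>1/k!$?
\end{problem}

Our proof uses hypercontractivity for polynomials of bounded degree. It says nothing when $p$ is exponential in $d$, nor about the constant $a(n)$ of the Weyl law \cite{LMN}.

\begin{problem}
Does \eqref{E:identity} persist when $\log p / \log d \to \infty$ at an arbitrary rate? This would give $a(n) \sim \sqrt{n/e}$.
\end{problem}

Corollary \ref{C:rigid} and Theorem \ref{T:min} suggest a non-linear form of Berry's conjecture.

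\begin{problem}
In the range of Theorem \ref{T:main}, is $\omega_{p_d}(\Sp^{d-1})$ realized by minimal hypersurfaces that follow the random wave model of degree $k$?
\end{problem}

\end{document}
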